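\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{Symplectic absorption}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Moser stability is generic on open manifolds. On every connected open manifold of dimension at least four, two generic symplectic forms are isotopic if and only if they are cohomologous and homotopic as nondegenerate forms, and every such class contains a form of this kind. On a manifold with one end, the same holds with any prescribed finite volume. This upgrades Gromov's $h$-principle from homotopy to isotopy, and it is a symplectic counterpart of the Greene--Shiohama theorem. Examples include a universal and homogeneous symplectic structure on $\R^{2n}$, and the generic symplectic excision of smoothly excisable sets.
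\end{abstract}

\maketitle

\section{Introduction}

Moser \cite{Moser} proved that every path of cohomologous symplectic forms on a closed manifold is induced by an isotopy. On a noncompact manifold his vector field can be incomplete, and one is left with the following question:
\begin{quotation}
Let $M$ be a noncompact manifold. When are two symplectic forms on $M$ isotopic? Is there a large class of forms for which the answer depends only on topology and volume?
\end{quotation}

In dimension two, Greene and Shiohama \cite{GS} showed that the only invariants are the orientation, the total area, and the set of ends of finite area. In any dimension, Gromov \cite{Gr69} showed that two symplectic forms on $M$ are joined by a path of cohomologous symplectic forms if and only if they are \emph{formally equivalent}, that is, cohomologous and homotopic through nondegenerate forms. However, he also showed that such a path need not come from an isotopy, even on $\R^{2n}$ \cite{Gr85}.

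Stability theorems on open manifolds have therefore assumed some control at infinity. Eliashberg and Gromov \cite{EG} and Cieliebak and Eliashberg \cite{CE} assume convexity. Curry, Pelayo and Tang \cite{CPT} and Hu and Shende \cite{HS} assume growth conditions.

One instance of the question is Weinstein's problem \cite{BW} of whether removing a ray changes a symplectic manifold. After work of Tang \cite{Tang}, it was solved by Stratmann \cite{Str} and by Karshon and Tang \cite{KT}. The latter excise many closed sets that can be swept to infinity along null directions. Groman \cite{Gro} found obstructions to the excision of symplectic hypersurfaces.

In contact topology, the structures that are overtwisted at infinity are classified up to isotopy by formal data; see Eliashberg \cite{El} and Borman, Eliashberg and Murphy \cite{BEM}. For symplectic forms, Eliashberg and Murphy \cite{EMu} proved an existence theorem on cobordisms with an overtwisted concave end. Their theorem does not address uniqueness.

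We answer the question for generic forms, on every connected open manifold $M$ of dimension at least four. We call a symplectic form \emph{absorbing} if every symplectic collar that can be attached abstractly to a compact domain in $M$ can be found inside $M$, unless the topology or the volume forbids it; see Definition~\ref{def:absorbing}. We prove the following.
\begin{itemize}
\item Two absorbing forms are isotopic if and only if they are formally equivalent and have the same volume (Theorem~\ref{thm:isotopy}).
\item Every formal class contains an absorbing form of infinite volume. If $M$ has one end, it also contains one of every finite volume (Theorem~\ref{thm:existence}, Corollary~\ref{cor:bijection}).
\item Absorbing forms are residual among all symplectic forms. If $M$ has one end, those of volume $v$ are residual among the forms of volume at most $v$ (Theorem~\ref{thm:generic}).
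\item Embeddings of codimension zero into an absorbing form satisfy an $h$-principle (Theorem~\ref{thm:embedding}).
\end{itemize}
For example, the symplectic forms on $\R^{2n}$ that induce a given orientation have a residual isotopy class, and every symplectic $\R^{2n}$ embeds in a form of this class. This is a symplectic analogue of the universal smoothing of $\R^4$ of Freedman and Taylor \cite{FT}. We do not classify forms of finite volume on manifolds with several ends, where further invariants appear; see Remark~\ref{rem:ends}.

Our method is an amalgamation theorem: a symplectic collar on a domain can always be inserted into $M$ after changing the form outside any given compact set. We attach the collar in small bumps. Before attaching a bump, we use a Hamiltonian isotopy to pull the piece of boundary that carries it out of the compact set. This is a partial excision, in the spirit of \cite{KT}, but of a box whose tail is transverse to it. The subtle point is that the box has a fixed size, whereas the passage through which it leaves can be arbitrarily thin. We wind it into a spiral. Related wrapping constructions appear in Lalonde and McDuff \cite{LM} and in Guth \cite{Guth}, and the idea of exposing a piece of boundary resembles one of Forstneri\v c and Wold \cite{FW}. Volume is handled with small cubes, following Katok \cite{Katok}. The passage from amalgamation to uniqueness follows Fra\"iss\'e's back-and-forth method \cite{Fr}; compare the telescope arguments of \cite{EG,EOY}. No contact topology is used, and dimension four needs no special treatment.

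Section~\ref{sec:prelim} fixes terminology and recalls Gromov's theorem. In Section~\ref{sec:expose} we expose a piece of boundary (Proposition~\ref{prop:expose}), and in Section~\ref{sec:amalgam} we deduce amalgamation (Theorem~\ref{thm:amalgam}). In Section~\ref{sec:generic} we show that absorbing forms exist and are generic. In Section~\ref{sec:moser} we classify them. Section~\ref{sec:examples} gives examples, including generic excision (Example~\ref{ex:excision}).

In what follows, $M$ is a connected noncompact manifold without boundary, of dimension $2n\ge4$, and all maps and forms are smooth. Two forms are \emph{isotopic} if one is the pullback of the other by the endpoint of a path of diffeomorphisms that starts at the identity, with no condition on supports. We write $\vol(A,\omega)=\int_A|\omega^n|/n!$.

\section{Preliminaries}\label{sec:prelim}

\subsection*{Domains and collars}
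A \emph{domain} is a compact submanifold of codimension zero with smooth boundary. ``Near $K$'' means ``on some neighbourhood of $K$''. A compact subset of $M$ is \emph{full} if no component of its complement is precompact. The \emph{hull} of a compact set is its union with the precompact components of its complement. The hull is compact and full, and each point outside it starts a properly embedded ray that avoids it. Every compact set lies in the interior of a full domain. The manifold $M$ has one end if and only if every full set has connected complement.

For a compact set $K$, let $\cD_K$ be the group of endpoints of compactly supported isotopies of $M$ that are the identity near $K$. A domain $B^+$ is a \emph{collar extension} of a domain $B$ if it is the union of $B$ with an outer collar $\partial B\times[0,1]$. By the isotopy extension theorem, every embedding $B^+\to M$ that is the identity near $B$ is the restriction of an element of $\cD_B$.

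\subsection*{Formal equivalence}
For symplectic forms $\omega,\omega'$ on $M$, we write $\omega\sim_K\omega'$ if
\begin{itemize}
\item $\omega'-\omega=d\sigma$ for a one-form $\sigma$ that vanishes near $K$, and
\item $\omega$ and $\omega'$ are joined by a homotopy of nondegenerate two-forms that is constant near $K$.
\end{itemize}
This is an equivalence relation, and it is natural under diffeomorphisms. When $K$ is empty it is formal equivalence, which we denote by $\sim$.

A \emph{deformation rel $K$} is a path $\omega_t=\omega_0+d\sigma_t$ of symplectic forms such that $\sigma_0=0$ and all the $\sigma_t$ vanish on a fixed neighbourhood of $K$. Its endpoints satisfy $\omega_0\sim_K\omega_1$. By Cartan's formula, if $e_t$ is an isotopy of embeddings of codimension zero that is constant near $K$, then $e_t^*\omega$ is a deformation rel $K$.

\begin{lemma}\label{lem:retract}
Let $B^+$ be a collar extension of $B$. If $\omega\sim_B\omega'$ and $\omega=\omega'$ near $B^+$, then $\omega\sim_{B^+}\omega'$.
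\end{lemma}

\begin{proof}
Let $N$ be a collar extension of $B^+$ on which $\omega=\omega'$. On $N$ the primitive $\sigma$ is closed, so it equals $df$ for a function $f$ that vanishes near $B$. Extend $f$ to $M$ and replace $\sigma$ by $\sigma-df$.

Nondegenerate forms are the sections of a fibre bundle. Over $N$, the given homotopy is a loop of sections that is constant near $B$. Because $N$ deformation retracts to $B$, this loop contracts through such loops. By the homotopy extension property, we can make the homotopy constant on $N$.
\end{proof}

\subsection*{Gromov's $h$-principle}
We use the relative form of Gromov's theorem; see \cite{Gr69} and \cite[\S\S4.3, 4.7, 7.2, 10.2]{EMi}. Part (c) is the compression of $M$ into a neighbourhood of the union of $K$ with a polyhedron of positive codimension, on which the proof of the other two parts is based.

\begin{theorem}[Gromov]\label{thm:gromov}
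Let $K\subset M$ be a full compact set, possibly empty.
\begin{itemize}
\item[(a)] Let $\beta$ be a closed two-form and $\eta$ a nondegenerate two-form on $M$, with $\eta=\beta+d\sigma$ near $K$. Then there is a one-form $\wt\sigma$ on $M$, equal to $\sigma$ near $K$, such that $\beta+d\wt\sigma$ is symplectic and is joined to $\eta$ by a homotopy of nondegenerate forms that is constant near $K$.
\item[(b)] If $\omega\sim_K\omega'$, then there is a deformation rel $K$ from $\omega$ to $\omega'$.
\item[(c)] Given a volume form on $M$ and $\eps>0$, there is an isotopy of embeddings $e_t\colon M\to M$, starting at the identity and constant near $K$, such that $e_1(M)\setminus K$ has volume less than $\eps$.
\end{itemize}
\end{theorem}

\begin{lemma}\label{lem:extend}
Let $K_0\subset K$ be compact sets with $K$ full, let $\omega$ be a symplectic form on $M$, and let $\eps>0$. Let $\tau_t$ be a deformation rel $K_0$, defined near $K$, with $\tau_0=\omega$. Then there is a symplectic form $\wt\omega\sim_{K_0}\omega$ on $M$ such that $\wt\omega=\tau_1$ near $K$ and $\vol(M\setminus K,\wt\omega)<\eps$.
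\end{lemma}

\begin{proof}
Let $\rho\colon M\to[0,1]$ be equal to $1$ near $K$ and supported where the deformation is defined. The formula $\eta_t(q):=\tau_{t\rho(q)}(q)$, extended by $\omega$, is a homotopy of nondegenerate forms on $M$ that is constant near $K_0$. Apply Theorem~\ref{thm:gromov}(a) to $\beta=\omega$ and $\eta=\eta_1$, and pull back the result by an embedding $e_1$ as in Theorem~\ref{thm:gromov}(c).
\end{proof}

\subsection*{Absorbing forms}
Let $B$ be a domain in $(M,\omega)$. A \emph{symplectic collar} on $B$ is a pair $(B^+,\tau)$, where $B^+$ is a collar extension of $B$ and $\tau$ is any symplectic form on $B^+$ that equals $\omega$ near $B$. We can always extend $\tau$ a little beyond $B^+$.

\begin{definition}\label{def:absorbing}
A symplectic form $\omega$ on $M$ is \emph{absorbing} if, for every full domain $B$ and every symplectic collar $(B^+,\tau)$ on $B$ with $\vol(B^+,\tau)<\vol(M,\omega)$, there is a symplectic embedding $(B^+,\tau)\to(M,\omega)$ that is the identity near $B$.
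\end{definition}

This property is invariant under diffeomorphisms.

\section{Exposing a face}\label{sec:expose}

\subsection{A model in $\R^{2n}$}
Write points of $\R^{2n}=\mathbb C^{n-1}\times\R^2$ as $(z;x,y)$, with $z_j=\sqrt{2I_j}\,e^{i\theta_j}$. The standard form is $\sum dI_j\wedge d\theta_j+dx\wedge dy$, and the Hamiltonian vector field of $H$ is defined by $\iota_{X_H}\omega=dH$. For $r>0$, consider the following subsets of the hyperplane $\{y=0\}$, where each condition is imposed for all $j$:
\begin{align*}
P&:=\{I_j\le 2r,\ |x|\le r\},\\
F&:=\{r\le I_j\le 2r,\ 0\le\theta_j\le\pi,\ |x|\le r\},\\
\ell&:=\{I_1=\dots=I_{n-1}\le r,\ \theta_j=0,\ x=0\}.
\end{align*}
So $F$ is a box in $P$, and $\ell$ is a segment in $P$ that joins $F$ to the origin. Let $Y$ be the half-axis $\{z=0,\ x=0,\ y\ge0\}$.

\begin{lemma}\label{lem:spiral}
Let $V$ be a neighbourhood of $P$, and let $b$ be an open ball centred at the origin. Then there is a Hamiltonian isotopy, compactly supported in $V$, that preserves $Y$ and whose endpoint takes $F\cup\ell$ into $b$.
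\end{lemma}

\begin{proof}
We first move $\Delta\cup\ell$ into $b$, where $\Delta:=F\cap\{x=0\}$. Fix $\Lambda>1$ such that $b$ contains $\{I_j\le 2r/\Lambda,\ |x|\le r/\Lambda,\ y=0\}$. Fix real numbers $c_1,\dots,c_{n-1}$ that are linearly independent over $\mathbb Q$, with $\pi\sum|c_j|\le r$. Put $\delta:=r/(4\Lambda)$ and
\[
\Delta':=\{\delta\le I_j\le 2r,\ 0\le\theta_j\le\pi,\ x=y=0\}\supset\Delta.
\]
For $\lambda\in[1,\Lambda]$, define $f_\lambda\colon\Delta'\to P$ by
\[
f_\lambda(I,\theta):=\Bigl(\bigl(\sqrt{2I_j/\lambda}\;e^{i\lambda\theta_j}\bigr)_j;\ \frac{\lambda-1}{\lambda^2}\sum_j c_j\theta_j,\ 0\Bigr).
\]
Then $f_1$ is the inclusion, $f_\Lambda(\Delta')\subset b$, and $f_\lambda^*\omega=\sum dI_j\wedge d\theta_j$. In particular, $f_\lambda$ is an immersion. Suppose that $\lambda>1$ and $f_\lambda(I,\theta)=f_\lambda(I',\theta')$. Then $I=I'$, the numbers $\lambda(\theta_j-\theta_j')/2\pi$ are integers, and $\sum c_j(\theta_j-\theta'_j)=0$. By the choice of the $c_j$, we get $\theta=\theta'$. So every $f_\lambda$ is an embedding.

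Because $f_\lambda^*\omega$ is independent of $\lambda$, the one-form $f_\lambda^*(\iota_{\partial_\lambda f_\lambda}\omega)$ is closed, hence exact, on $\Delta'$. So there is a time-dependent Hamiltonian $H_\lambda$, compactly supported in $V$, whose vector field along $f_\lambda(\Delta')$ is $\partial_\lambda f_\lambda$. Let $\ell'$ be the segment $\{I_1=\dots=I_{n-1},\ \theta=0\}$ in $\Delta'$. Along $f_\lambda(\ell')$, the vector $\partial_\lambda f_\lambda$ is tangent to the line through $\ell$. So $H_\lambda$ is constant on $f_\lambda(\ell')$, and we can choose the constant to be zero.

Let $\chi$ be a function that equals $1$ on $\{\min_j I_j\ge2\delta\}$ and is supported in $\{\min_j I_j>\delta\}$. Consider the flow of $\chi H_\lambda$. It fixes $Y$, and on $\Delta$ it agrees with $f_\lambda$. Take a point of $\ell$ with $I_1\le r/\lambda$. Either $\chi$ vanishes near this point, or the point lies on $f_\lambda(\ell')$, where $H_\lambda=0$ and so $X_{\chi H_\lambda}=\chi X_{H_\lambda}$. In both cases the vector field is tangent to $\ell$. Thus, at time $\lambda$, the flow takes $\ell$ onto $\ell\cap\{I_1\le r/\lambda\}$. Its endpoint $\Psi_2$ takes $\Delta\cup\ell$ into $b$.

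Next, consider the Hamiltonian $-xy\chi'$, where $\chi'$ equals $1$ near $P$ and is compactly supported in $V$. Along $P$ its vector field is $-x\,\partial_x$. Along $Y$ it is a multiple of $y\,\partial_y$. So its flow preserves $Y$, fixes $\ell$, and contracts $F$ towards $\Delta$. After a long enough time we get a map $\Psi_1$ that takes $F\cup\ell$ into the neighbourhood $\Psi_2^{-1}(b)$ of $\Delta\cup\ell$. The composition $\Psi_2\Psi_1$ is as required.
\end{proof}

\subsection{Faces of a domain}
Let $W$ be a domain in a symplectic manifold. Suppose that a Darboux chart identifies an open set with a neighbourhood of $P$, for some $r>0$, in such a way that $W$ corresponds to $\{y\le0\}$. We then call the image of $F$ a \emph{face} of $W$, and we keep the names $P,F,\ell$ for the images. The interior of a face is taken in $\partial W$.

\begin{lemma}\label{lem:faces}
Each point $q\in\partial W$ has a neighbourhood $G$ in the ambient manifold with the following property. For every domain $W'$ that is sufficiently $C^\infty$-close to $W$, the set $G\cap\partial W'$ lies in the interior of a face of $W'$.
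\end{lemma}

\begin{proof}
Complete a defining function $y$ of $W$ to Darboux coordinates $(z;x,y)$ near $q$. For small $r$, and after a translation in $z$ and $x$, the chart contains $P$, and $q$ lies in the interior of $F$. To construct such coordinates, one takes $x$ to be the signed time of the Hamiltonian flow of $y$ from a fixed transversal. One then chooses Darboux coordinates on $\{x=y=0\}$ and spreads them by the commuting flows of $x$ and $y$. Using Moser's method on $\{x=y=0\}$, each step depends continuously on $y$. So nearby domains have nearby charts.
\end{proof}

The first step in the next proof is a compactly supported version of the excision of a ray in \cite{KT}.

\begin{proposition}\label{prop:expose}
Let $F$ be a face of a domain $W$ in $(M,\omega)$. Let $R$ be a properly embedded ray that coincides with $Y$ near its initial point and meets $W$ only at that point. Let $C\subset M$ be compact, let $\Gamma$ be a compact initial arc of $R$ that contains $R\cap C$, and let $U$ be a neighbourhood of $P\cup\Gamma$. Then there is a Hamiltonian isotopy, compactly supported in $U$, whose endpoint $\psi$ satisfies
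\[
\psi(C)\cap(F\cup\ell\cup R)=\emptyset .
\]
\end{proposition}

\begin{proof}
Extend $R$ a little along the negative $y$-axis, to an open curve $R'$. Choose a vector field on $R'$, compactly supported in $R'\cap U$, that points backwards or vanishes at each point and is nonzero on $\Gamma$. It extends to a Hamiltonian vector field with compact support in $U$: take a function that vanishes on $R'$ and has the appropriate normal derivative. The flow preserves $R'$, and after a long enough time it takes $C\cap R'$ into $R'\setminus R$. We get a map $\psi_0$ such that $\psi_0(C)$ is disjoint from $R$. So $\psi_0(C)$ is also disjoint from some ball $b$ about the origin of the chart.

Choose a neighbourhood $V\subset U$ of $P$ in the chart, so thin that $V\cap R=V\cap Y$. Lemma~\ref{lem:spiral} gives a map $\Psi$ with $\Psi(F\cup\ell\cup R)\subset b\cup R$. Take $\psi:=\Psi^{-1}\psi_0$.
\end{proof}

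\section{From exposing to amalgamation}\label{sec:amalgam}

In this section we fix an open subset $O$ of $M$. We call a domain $B\subset O$ \emph{accessible} if no component of $O\setminus B$ is precompact in $M$. A collar extension in $O$ of an accessible domain is accessible. The main case is $O=M$, in which ``accessible'' means ``full''. Other sets $O$ are needed only in Example~\ref{ex:excision}.

We begin by attaching a single bump.

\begin{lemma}\label{lem:bump}
Let $W$ be a domain in a symplectic manifold $(N,\tau)$ of dimension $2n$, with boundary $\Sigma$ and outer collar $\Sigma\times[0,1)$. Let $h\colon\Sigma\to[0,1)$ be supported in the interior of a face $F$ of $W$, and let
\[
W':=W\cup\{(q,s)\mid 0\le s\le h(q)\}.
\]
Let $\omega$ be a symplectic form on $M$, and let $g$ be a symplectic embedding of a neighbourhood of $W$ into $(O,\omega)$ such that $g(W)$ is accessible. Let $A\subset\operatorname{int}W$ and $C\subset M$ be compact, and let $\eps>0$.

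Then there are a symplectic form $\wt\omega\sim_C\omega$ on $M$ and a symplectic embedding $\wt g$ of a neighbourhood of $W'$ into $(O,\wt\omega)$, such that $\wt g=g$ near $A$ and
\[
\vol(M,\wt\omega)\le\vol(M,\omega)+\vol(W'\setminus W,\tau)+\eps .
\]
\end{lemma}

\begin{proof}
\emph{Exposing the face.} The set $g(F)$ is a face of $g(W)$. Because $g(W)$ is accessible, we can continue a short initial segment of $Y$, within $O\setminus g(W)$, to a point outside the hull of $C\cup g(W)$. From there we continue to infinity outside this hull. By general position, we obtain a ray $R$ and an arc $\Gamma\subset O$ as in Proposition~\ref{prop:expose}. Apply that proposition with $U\subset O\setminus g(A)$, and put
\[
g_1:=\psi^{-1}\circ g,\qquad R_1:=\psi^{-1}(R).
\]
Then $g_1$ is a symplectic embedding into $(O,\omega)$ that equals $g$ near $A$. The set $C$ is disjoint from $g_1(F\cup\ell)\cup R_1$, and $R_1$ meets $g_1(W)$ only at its initial point.

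Choose a connected open neighbourhood $G$ of $F\cup\ell$ in $\Sigma$ and a number $\delta\in(0,1)$, such that $g_1$ is defined on $W\cup(\Sigma\times[0,\delta))$ and the set
\[
T:=g_1(G\times(0,\delta))
\]
is disjoint from $C$. Then $T$ is connected, is disjoint from $C\cup g_1(W)$, and meets $R_1$. So it lies in a component of $M\setminus(C\cup g_1(W))$ that is not precompact. That is, $T$ is disjoint from the hull $K_0$ of $C\cup g_1(W)$.

\emph{Attaching the bump.} Let $k_t\colon[0,1)\to[0,1)$ be an isotopy of embeddings that starts at the identity, is the identity on $[0,\delta/2]$, and satisfies $k_1([0,1))\subset[0,\delta)$. Let $\kappa_t$ be the identity on $W$ and $(q,s)\mapsto(q,k_t(s))$ on the collar. Put
\[
\wt g:=g_1\circ\kappa_1,\qquad K:=K_0\cup\wt g(W').
\]
The set $K\setminus K_0=\wt g(W'\setminus W)$ is the region in $T$ under the graph of a function with compact support in $G$. Removing it does not disconnect the component of $M\setminus K_0$ that contains $T$. So $K$ is full.

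On the image of $\wt g$, consider the forms $\tau_t:=\wt g_*\kappa_{1-t}^*\tau$. They are a deformation rel $g_1(W)$, from $\tau_0=(g_1)_*\tau=\omega$ to $\tau_1=\wt g_*\tau$. We have $K_0\cap\wt g(W')=g_1(W)$. So this deformation near $\wt g(W')$ and the constant deformation near $K_0$ fit together into a deformation rel $K_0$ that is defined near $K$. Lemma~\ref{lem:extend} gives a form $\wt\omega\sim_{K_0}\omega$ that equals $\wt g_*\tau$ near $\wt g(W')$. Its volume is at most $\vol(K_0,\omega)+\vol(W'\setminus W,\tau)+\eps$.
\end{proof}

When the volume is finite, we first embed most of the collar without changing $\omega$.

\begin{lemma}\label{lem:cubes}
Let $(B^+,\tau)$ be a symplectic collar on a domain $B$ in $(O,\omega)$. Suppose that $O\setminus B$ is connected and that $\vol(B^+,\tau)<\vol(O,\omega)$. Then for each $\eps>0$ there is a collar extension $W_0$ of $B$ such that
\begin{itemize}
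\item $B^+$ is a collar extension of $W_0$, and $\vol(B^+\setminus W_0,\tau)<\eps$;
\item a neighbourhood of $W_0$ in $(B^+,\tau)$ has a symplectic embedding into $(O,\omega)$ that is the identity near $B$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $w$ be smaller than the volume of a symplectic manifold. Finitely many disjoint Darboux charts cover a volume greater than $w$. Using grids in these charts, we find, for every sufficiently small $s$, disjoint closed standard cubes of side $s$ with total volume greater than $w$. Hence there are disjoint cubes $Q_1,\dots,Q_m$ in the interior of $(B^+\setminus B,\tau)$ that cover all but $\eps$ of its volume, and disjoint cubes $Q'_1,\dots,Q'_m$ of the same size in $(O\setminus B,\omega)$. The identity near $B$ and the identifications $Q_i\cong Q_i'$ give a symplectic embedding $g$ near $B\cup\bigcup Q_i$.

Join $\partial B$ to the cubes $Q_i$ by disjoint arcs $\gamma_i$ in the collar, which meet $B$ and the cubes only at their endpoints, transversely. Because $O\setminus B$ is connected, we can join $\partial B$ to the cubes $Q'_i$ by similar arcs $\gamma'_i$ in $O$ that agree with $g\circ\gamma_i$ near their endpoints. The stabilizer of a nonzero vector in the symplectic group is connected. So $g$ extends to an embedding near $X:=B\cup\bigcup(\gamma_i\cup Q_i)$ that takes $\gamma_i$ to $\gamma'_i$ and is symplectic at the points of $X$. By the relative Moser method along the arcs, we can make it symplectic near $X$ without changing it near $B$ and the cubes.

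Finally, shrinking each cube and sliding it along its arc gives an isotopy of $B^+$ that is supported near $X$, is the identity near $B$, and moves the cubes into a thin collar extension of $B$. Let $W_0$ be the preimage of that collar extension under the endpoint of this isotopy.
\end{proof}

\begin{theorem}[Amalgamation]\label{thm:amalgam}
Let $\omega$ be a symplectic form on $M$, let $(B^+,\tau)$ be a symplectic collar on an accessible domain $B\subset O$, and let $C\subset M$ be compact. Then there are a symplectic form $\wt\omega\sim_C\omega$ on $M$ and a symplectic embedding $(B^+,\tau)\to(O,\wt\omega)$ that is the identity near $B$.

Suppose in addition that $O\setminus B$ is connected and that $M\setminus O$ has measure zero. If $v<\infty$ satisfies $\vol(M,\omega)\le v$ and $\vol(B^+,\tau)<v$, then we can arrange that $\vol(M,\wt\omega)<v$.
\end{theorem}

\begin{proof}
We may assume that $C$ is full and contains $B$. Let $W_0$ be a thin collar extension of $B$ near which $\tau=\omega$, and let $g$ be the identity near $W_0$.

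Write $B^+=W_0\cup(\Sigma\times[0,1])$, and extend $\tau$ to a larger collar, which we parametrize as $\Sigma\times[0,2)$. For a function $u\colon\Sigma\to[0,1]$, put
\[
W_u:=W_0\cup\{(q,s)\mid 0\le s\le u(q)\}.
\]
By Lemma~\ref{lem:faces} and the compactness of $\Sigma\times[0,1]$, there is a number $\delta>0$ with the following property. If $u$ is sufficiently $C^\infty$-close to a constant, then its graph over any subset of $\Sigma$ of diameter less than $\delta$ lies in the interior of a face of $W_u$. Let $\chi_1,\dots,\chi_m$ be a partition of unity on $\Sigma$ whose supports have diameter less than $\delta$. For large $k$, consider the functions
\[
u=(j+\chi_1+\dots+\chi_i)/k,\qquad 0\le j<k,\quad 0\le i\le m,
\]
in lexicographic order of $(j,i)$. They give a finite sequence of domains from $W_0$ to $B^+$, each obtained from the previous one by a bump as in Lemma~\ref{lem:bump}.

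Apply that lemma to the bumps in turn, always with $A=B$ and with the same $C$. At each stage the embedding is the identity near $B$. So the image of the current domain is a collar extension of $B$ in $O$, hence is accessible, and the next step applies. This proves the first claim. It also shows that, for any prescribed $\eps>0$, we can arrange that
\begin{equation}\label{eq:vol}
\vol(M,\wt\omega)\le\vol(M,\omega)+\vol(B^+\setminus W_0,\tau)+\eps .
\end{equation}

For the second claim, choose $w<v$ that is larger than both $\vol(C,\omega)$ and $\vol(B^+,\tau)$. Let $Q$ be a small closed ball disjoint from $C$. Then $C\cup Q$ is full. Multiplying $\omega$ near $Q$ by positive constants is a deformation rel $C$, by which we can make the volume of $C\cup Q$ equal to $w$. By Lemma~\ref{lem:extend}, we may therefore assume that
\[
\vol(B^+,\tau)<\vol(M,\omega)<v.
\]
Put $\eps:=(v-\vol(M,\omega))/2$. Run the above argument starting from the domain $W_0$ and the embedding given by Lemma~\ref{lem:cubes}. Then \eqref{eq:vol} gives $\vol(M,\wt\omega)<v$.
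\end{proof}

\section{Absorption is generic}\label{sec:generic}

Fix $v\in(0,\infty]$, and \emph{assume that $v=\infty$ or that $M$ has one end}. Let $\cS_v$ be the space of symplectic forms on $M$ of volume at most $v$, with the compact-open $C^\infty$ topology. Let $\cS_{v,a}$ be its subspace of forms in a class $a\in H^2(M;\R)$. These are $G_\delta$ subsets of a Fr\'echet space, so they are Baire spaces. A subset is \emph{residual} if it contains a countable intersection of dense open sets.

Let $O$ be either $M$ or a connected open subset of $M$ that has one end and whose complement has measure zero. In both cases, a domain $B$ that is full in $O$ is accessible, and if $v<\infty$ then $O\setminus B$ is connected. So Theorem~\ref{thm:amalgam} applies to it, and produces forms in $\cS_v$ from forms in $\cS_v$.

The domains in $O$ form a separable space in the $C^\infty$ topology. So we can fix a countable family of full domains of $O$ that contains arbitrarily thin collar extensions of every full domain of $O$. For each $B$ in the family, fix a collar extension $B^+\subset O$ and a countable base for the space of symplectic forms on $B^+$ of volume less than $v$. A \emph{task} is a pair $(B,\cU)$ with $\cU$ in this base. A form $\omega$ on $M$
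\begin{itemize}
\item \emph{poses} the task if some form in $\cU$ equals $\omega$ near $B$;
\item \emph{solves} the task if $g^*\omega\in\cU$ for some embedding $g\colon B^+\to O$ that is the identity near $B$.
\end{itemize}

\begin{lemma}\label{lem:tasks}
If $\omega\in\cS_v$ solves every task that it poses, then $\omega|_O$ is absorbing and has volume $v$.
\end{lemma}

\begin{proof}
We claim that every symplectic collar of volume less than $v$ on a full domain of $O$ embeds as in Definition~\ref{def:absorbing}. Enlarge the collar slightly, replace the domain by a thin collar extension $B$ from our family, and identify the enlarged collar with $B^+$ by a diffeomorphism that is the identity near $B$. It is then enough to treat a symplectic collar $(B^+,\tau)$ of volume less than $v$, and to embed a given domain $W\subset\operatorname{int}B^+$ that contains $B$ in its interior.

Let $\cU$ be a small basic neighbourhood of $\tau$. Then $\omega$ poses $(B,\cU)$, so it solves it, with some embedding $g$. The closed form $g^*\omega-\tau$ is small and vanishes near $B$. Integration along the collar lines gives a small primitive that vanishes near $B$. If $\cU$ is small enough, the forms $(1-t)\tau+tg^*\omega$ are symplectic, and their Moser flow is defined on $W$ up to time $1$. We get an embedding $\mu\colon W\to B^+$ that is the identity near $B$, with $\mu^*g^*\omega=\tau$. This proves the claim.

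A standard ball of any volume less than $v$ is a symplectic collar on a small Darboux ball. So the claim also shows that $\vol(O,\omega)=v$.
\end{proof}

\begin{theorem}\label{thm:generic}
The absorbing forms of volume $v$ are residual in $\cS_v$ and in each $\cS_{v,a}$. More generally, so are the forms whose restriction to $O$ is absorbing and has volume $v$.
\end{theorem}

\begin{proof}
Work in either space, and fix a task. The set $\mathcal G$ of forms that solve it is open. Suppose that $\omega$ poses it. By Theorem~\ref{thm:amalgam}, for each compact set $C$ there is a form in $\mathcal G$ that equals $\omega$ near $C$. So $\omega\in\overline{\mathcal G}$. Thus the forms that pose the task without solving it lie in $\overline{\mathcal G}\setminus\mathcal G$, which is closed and nowhere dense. There are countably many tasks, so the result follows from Lemma~\ref{lem:tasks}.
\end{proof}

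If $M$ has infinite topological type, a formal class need not be open. So existence in a given formal class needs a separate argument.

\begin{theorem}\label{thm:existence}
For every $\omega\in\cS_v$ and every compact set $K\subset M$, there is an absorbing form $\wt\omega\sim_K\omega$ of volume $v$.
\end{theorem}

\begin{proof}
Take $O=M$, and enumerate the tasks as $(B_k,\cU_k)$ for $k\ge1$. Put $\omega_0:=\omega$. We recursively choose compact sets $C_k$ that exhaust $M$, and forms $\omega_k\sim_{C_k}\omega_{k-1}$ in $\cS_v$. The interior of $C_k$ is to contain $K$, $B_k$, all the earlier sets $C_j$, and the images of all the embeddings found so far. If $\omega_{k-1}$ poses the $k$th task, Theorem~\ref{thm:amalgam} gives $\omega_k$ and an embedding with which $\omega_k$ solves it. Otherwise we put $\omega_k:=\omega_{k-1}$.

The sequence $\omega_k$ is eventually constant on each compact set. Its limit $\wt\omega$ lies in $\cS_v$ and solves every task that it poses. So it is absorbing and has volume $v$, by Lemma~\ref{lem:tasks}. The sum of the primitives and the concatenation of the homotopies are locally finite, and they show that $\wt\omega\sim_K\omega$.
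\end{proof}

\begin{remark}\label{rem:ends}
Our assumption on the ends reflects an additional invariant. Let $\omega=d\alpha$ have finite volume on $S^{2n-1}\times\R$. Then
\[
\lim_{s\to\infty}\int_{S^{2n-1}\times\{s\}}\alpha\wedge\omega^{n-1}
\]
is finite, is independent of $\alpha$, and is invariant under isotopy. It distinguishes round shells in $\R^{2n}$ that have the same volume and different outer radii.
\end{remark}

\section{Moser stability, revisited}\label{sec:moser}

Moser's method lifts a deformation for a short time, at the cost of a collar. An absorbing form gives the collar back, and so the lifting can continue.

\begin{proposition}\label{prop:lift}
Let $\omega$ be an absorbing form of volume $v\in(0,\infty]$. Let $A$ be a full compact set, possibly empty, and let $\omega'\sim_A\omega$ be a symplectic form of volume at most $v$. Then for every full domain $B$ that contains $A$ in its interior, there is $\phi\in\cD_A$ such that $\phi^*\omega\sim_B\omega'$.
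\end{proposition}

\begin{proof}
By Theorem~\ref{thm:gromov}(b), there is a deformation $\omega_t=\omega+d\sigma_t$ rel $A$ from $\omega$ to $\omega'$. We may assume that every $\omega_t$ has volume at most $v$. Indeed, if $v<\infty$, choose a volume form that dominates those of all the $\omega_t$. By Theorem~\ref{thm:gromov}(c), there is an isotopy of embeddings $e_t$, constant near $A$, such that $\vol(e_1(M),\omega_t)<v$ for all $t$. Replace $\omega_t$ by the concatenation of $e_t^*\omega$, $e_1^*\omega_t$, and $e_{1-t}^*\omega'$, suitably reparametrized.

Let $B'$ be a collar extension of $B$, and let $B''$ be a collar extension of $B'$. Let $\rho$ be a compactly supported function that equals $1$ on $B'$. Define a time-dependent vector field $X_s$ by
\[
\iota_{X_s}\omega_s=-\rho\,\dot\sigma_s .
\]
It has compact support and vanishes near $A$. Let $\mu_{s,t}\in\cD_A$ be its flow from time $t$ to time $s$. There is an $\eps>0$ such that $\mu_{s,t}(B)\subset\operatorname{int}B'$ whenever $|s-t|<\eps$. We have
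\[
\frac{\partial}{\partial s}\,\mu_{s,t}^*\omega_s=d\,\mu_{s,t}^*\bigl((1-\rho)\dot\sigma_s\bigr),
\]
and the primitive on the right vanishes near $B$ for such $s$ and $t$. Therefore
\begin{equation}\label{eq:moser}
\mu_{s,t}^*\omega_s\sim_B\omega_t\qquad\text{whenever }|s-t|<\eps .
\end{equation}

Call $s\in[0,1]$ \emph{good} if $\phi^*\omega\sim_B\omega_s$ for some $\phi\in\cD_A$. Then $0$ is good. It is enough to show that if $s$ is good and $|s-t|<\eps$, then $t$ is good.

So suppose that $\phi^*\omega\sim_B\omega_s$. The form $\phi^*\omega$ is absorbing, and $(B'',\omega_s)$ is a symplectic collar on $B$ in $(M,\phi^*\omega)$, of volume less than $v$. So it embeds, and the embedding extends to an element $\alpha\in\cD_B$. Then $(\phi\alpha)^*\omega=\omega_s$ on $B''$, and
\[
(\phi\alpha)^*\omega\sim_B\phi^*\omega\sim_B\omega_s.
\]
By Lemma~\ref{lem:retract}, $(\phi\alpha)^*\omega\sim_{B'}\omega_s$. Pull this back by $\mu_{s,t}$. Because $B\subset\mu_{s,t}^{-1}(B')$, and by \eqref{eq:moser},
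\[
(\phi\alpha\mu_{s,t})^*\omega\sim_B\mu_{s,t}^*\omega_s\sim_B\omega_t .
\]
So $t$ is good.
\end{proof}

\begin{theorem}[Moser stability for absorbing forms]\label{thm:isotopy}
Two absorbing forms $\omega_0,\omega_1$ on $M$ are isotopic if and only if they have the same volume and are formally equivalent. If they have the same volume and $\omega_0\sim_A\omega_1$ for a full compact set $A$, then the isotopy can be chosen to be the identity near $A$.
\end{theorem}

\begin{proof}
An isotopy preserves the volume and the formal class. Conversely, suppose that the volumes agree and that $\omega_0\sim_A\omega_1$, where $A$ may be empty. Let $L_1\subset L_2\subset\cdots$ be an exhaustion of $M$ by compact sets. We construct full sets $K_k$ and diffeomorphisms $\phi_k,\psi_k$ such that
\[
\phi_k^*\omega_0\sim_{K_k}\psi_k^*\omega_1 ,
\]
starting from $K_0:=A$ and $\phi_0=\psi_0:=\mathrm{id}$.

For odd $k$, let $K_k$ be a full domain whose interior contains $K_{k-1}\cup L_k\cup\psi_{k-1}^{-1}(L_k)$. Apply Proposition~\ref{prop:lift} to the absorbing form $\phi_{k-1}^*\omega_0$, with $\omega'=\psi_{k-1}^*\omega_1$. We get $\alpha_k\in\cD_{K_{k-1}}$ such that $\phi_k:=\phi_{k-1}\alpha_k$ and $\psi_k:=\psi_{k-1}$ are as required. For even $k$, exchange the roles of the two forms.

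For $j\ge k$ we have $\phi_j=\phi_k$ and $\psi_j=\psi_k$ near $K_k$. So the two sequences converge to embeddings $\phi,\psi\colon M\to M$ with $\phi^*\omega_0=\psi^*\omega_1$. They are onto, because $\psi(K_k)\supset L_k$ for odd $k$ and $\phi(K_k)\supset L_k$ for even $k$.

Concatenate the isotopies of the successive factors of $\phi$ over time intervals that accumulate at $1$. On each compact set the resulting path is constant for times close to $1$. So it is a smooth path of diffeomorphisms from the identity to $\phi$, and it is the identity near $A$. The same holds for $\psi$, and hence for $\phi\psi^{-1}$, which pulls $\omega_0$ back to $\omega_1$.
\end{proof}

\begin{corollary}\label{cor:bijection}
Let $v\in(0,\infty]$, and assume that $v=\infty$ or that $M$ has one end. Then the isotopy classes of absorbing forms of volume $v$ correspond bijectively to the pairs that consist of a class in $H^2(M;\R)$ and a homotopy class of almost complex structures on $M$.
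\end{corollary}

\begin{proof}
Homotopy classes of almost complex structures correspond to homotopy classes of nondegenerate two-forms. By Theorem~\ref{thm:gromov}(a) and (c), each pair is represented in $\cS_v$. Now apply Theorems~\ref{thm:existence} and~\ref{thm:isotopy}.
\end{proof}

\begin{theorem}\label{thm:embedding}
Let $\omega$ be an absorbing form of volume $v\in(0,\infty]$.
\begin{itemize}
\item[(a)] Let $\omega'\sim\omega$ be a symplectic form of volume at most $v$. Then the identity is isotopic, through embeddings, to a symplectic embedding $(M,\omega')\to(M,\omega)$.
\item[(b)] Let $W$ be a full domain, and let $\tau$ be a symplectic form near $W$ that is formally equivalent there to $\omega$, with $\vol(W,\tau)<v$. Then the inclusion of $W$ is isotopic to a symplectic embedding $(W,\tau)\to(M,\omega)$.
\end{itemize}
\end{theorem}

\begin{proof}
For (a), repeat the proof of Theorem~\ref{thm:isotopy}, with $\psi_k=\mathrm{id}$ and with every step of the odd kind. For (b), extend the homotopy from $\omega$ to $\tau$ over $M$, as in the proof of Lemma~\ref{lem:extend}. Theorem~\ref{thm:gromov}(a) and (c) then give a form $\omega'\sim\omega$, of volume less than $v$, that equals $\tau$ near $W$. Now apply (a).
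\end{proof}

\section{Examples}\label{sec:examples}

We start with manifolds on which there are no formal invariants.

\begin{example}[Universal cell]\label{ex:cell}
Let $M$ be oriented and contractible, for instance $\R^{2n}$ or an exotic $\R^4$, and let $v\in(0,\infty]$. Consider the symplectic forms on $M$ of volume at most $v$ that induce the given orientation. Among them is a form $\Omega_v$ with the following properties.
\begin{itemize}
\item Its isotopy class is residual among these forms.
\item Each of these forms embeds symplectically in $(M,\Omega_v)$.
\item Every symplectomorphism between two smoothly embedded closed $2n$-discs in $(M,\Omega_v)$ extends to a symplectomorphism of $(M,\Omega_v)$.
\end{itemize}
\end{example}

\begin{proof}
The manifold $M$ has one end, and all these forms are formally equivalent. Let $\Omega_v$ be an absorbing one of volume $v$. The first two claims follow from Theorems~\ref{thm:generic}, \ref{thm:isotopy} and~\ref{thm:embedding}.

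For the third claim, extend the given map $D\to D'$ symplectically to a neighbourhood of $D$. By the disc theorem of Palais and Cerf, it agrees near $D$ with a diffeomorphism $f$ of $M$. The form $f^*\Omega_v$ is absorbing and equals $\Omega_v$ near $D$. Because $M$ deformation retracts to $D$, we have $f^*\Omega_v\sim_D\Omega_v$. Theorem~\ref{thm:isotopy} gives a diffeomorphism $\phi$, equal to the identity near $D$, with $\phi^*f^*\Omega_v=\Omega_v$. Then $f\phi$ is the required extension.
\end{proof}

In particular, $(\R^{2n},\Omega_\infty)$ contains Gromov's exotic structures \cite{Gr85}, so it does not embed in the standard $\R^{2n}$.

We now return to excision. The hypothesis on isotopy in the next example holds whenever $Z$ is excised by the time-$1$ flow of a vector field, in the sense of \cite{KT}.

\begin{example}[Generic excision]\label{ex:excision}
Let $M$ have one end, and let $Z\subset M$ be a closed set of measure zero. Suppose that the inclusion $M\setminus Z\to M$ is isotopic, through embeddings, to a diffeomorphism onto $M$. Then, for every $v\in(0,\infty]$, the forms $\omega$ for which $(M\setminus Z,\omega)$ is symplectomorphic to $(M,\omega)$ are residual in $\cS_v$.
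\end{example}

\begin{proof}
Let $O:=M\setminus Z$, and let $h\colon O\to M$ be the diffeomorphism. Then $O$ is connected and has one end. By Theorem~\ref{thm:generic}, for a residual set of forms $\omega$, both $\omega$ and $\omega|_O$ are absorbing and have volume $v$. The isotopy shows that $h^*\omega\sim\omega|_O$. Apply Theorem~\ref{thm:isotopy} on the manifold $O$.
\end{proof}

Genericity cannot be dropped here. In the standard open ball in $\mathbb C^2$, the set $Z=\{\operatorname{Im}z_1=0,\ \operatorname{Im}z_2\ge0\}$ satisfies the hypotheses. It contains the real disc, whose removal decreases the Gromov width, by a theorem of Biran \cite{Biran}.

\begin{example}[Lagrangian submanifolds]
Let $\omega$ be absorbing, and let $L\subset M$ be a closed $n$-dimensional submanifold with $[\omega]|_L=0$. Suppose that $L$ is totally real for an almost complex structure $J$ in the homotopy class determined by $\omega$. Then $L$ is isotopic to a Lagrangian submanifold.
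\end{example}

\begin{proof}
Identify a thin tubular neighbourhood $W$ of $L$ with a disc bundle in $T^*L$, so that the canonical form $\tau$ tames $J$. Then $\tau$ is formally equivalent to $\omega$ near $W$. Because $n\ge2$, the domain $W$ is full. Apply Theorem~\ref{thm:embedding}(b).
\end{proof}

Our last example concerns closed manifolds, where formally equivalent symplectic forms need not be isotopic, as McDuff showed \cite{McD}.

\begin{example}[Punctured closed manifolds]
Let $\omega_0$ and $\omega_1$ be formally equivalent symplectic forms on a closed connected manifold $X$ of dimension at least four, and let $U$ be an open neighbourhood of a point $p\in X$. Then there are isotopic symplectic forms $\omega'_0$ and $\omega'_1$ on $X\setminus\{p\}$ such that $\omega'_i$ equals $\omega_i$ outside $U$ and has the same total volume as $\omega_i$.
\end{example}

\begin{proof}
The manifold $M:=X\setminus\{p\}$ has one end, and $\omega_0$ and $\omega_1$ have the same volume $v$. Apply Theorem~\ref{thm:existence} to each $\omega_i|_M$, with $K:=X\setminus U$. The two resulting forms are isotopic by Theorem~\ref{thm:isotopy}.
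\end{proof}

\end{document}
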